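\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Ergodicity of coexpanding group actions]
{On ergodicity of coexpanding groups of volume preserving $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Zhang's criterion for the stable transitivity of
finitely many volume preserving diffeomorphisms, in a stronger form: if $C^1$
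maps expand covectors on average, then they act ergodically. The proof shows
that invariant $L^2$ functions lie in $H^1$, using a partition of unity,
Plancherel's theorem and Jensen's inequality. We recover both of Zhang's
applications with ergodicity in place of transitivity. The first concerns
perturbations of rotations of the sphere. In the second, on groups containing a
map with a dominated splitting, we also remove the assumption on the H\"older
exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension
$d\ge2$, with volume $\mu$. We write $\Diff^r(M,\mu)$ for the group of $C^r$
diffeomorphisms preserving $\mu$. A finite family
$\{f_i\}_{i=1}^m\subset\Diff^1(M,\mu)$ is called an \emph{IFS} (iterated
function system). A word $\omega\in\{1,\dots,m\}^n$ of length $|\omega|=n$
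determines the map $f_\omega=f_{\omega_n}\circ\dots\circ f_{\omega_1}$.

\begin{defi}
An IFS is \emph{transitive} if $\{f_\omega(x):|\omega|\ge1\}$ is dense for some
$x\in M$. It is \emph{ergodic} if every Borel set that is invariant modulo null
sets under all the $f_i$ is null or conull. It is \emph{$C^1$-stably ergodic} if
every sufficiently $C^1$-close IFS in $\Diff^1(M,\mu)$ is ergodic.
\end{defi}

Both properties are expected to be typical as soon as $m\ge2$; see the
conjectures in \cite{DK,KN}. Dolgopyat and Krikorian \cite{DK} proved that
rotations which topologically generate $\SO(d+1)$ remain ergodic on $\Sph^d$
after a small smooth conservative perturbation, provided that $d$ is even. In
odd dimensions a Lyapunov exponent may vanish, and their Hopf argument does not
apply. Zhang \cite{Z} overcame this at the level of closed invariant sets. He
showed that a $C^{1+\epsilon}$ IFS satisfying two averaged growth conditions,
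which he calls \emph{uniform}, has no proper closed invariant set of positive
volume. His proof uses Pesin theory, lower bounds for the size of random stable
manifolds, and absolute continuity.

Later work relies on the following condition, named by DeWitt and Dolgopyat
\cite{DD}. For $\xi\in T_x^*M$ we put
$f_*\xi=\xi\circ(D_xf)^{-1}\in T^*_{f(x)}M$.

\begin{defi}\label{def coexp}
An IFS is \emph{coexpanding} (on average) if there is $n\ge1$ such that
\begin{equation}\label{coexp}
\sum_{|\omega|=n}\log|(f_\omega)_*\xi|>0
\qquad\text{for every unit covector }\xi .
\end{equation}
\end{defi}

For smooth coexpanding systems, \cite{DD} uses pseudodifferential operators to
obtain an essential spectral gap on $H^s$ for small $s>0$. This gives finitely
many ergodic components. DeWitt, Dolgopyat and Zhang \cite{DDZ} then proved
ergodicity for $C^3$ systems with a codimension one hyperbolicity gap, a
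condition that implies coexpansion, and so settled the case of odd dimensional
spheres. They combine \cite{DD} with strong stable manifolds and a curved
multilinear Kakeya estimate. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}
obtain ergodicity for smooth systems under more general gap conditions, again
through the geometry of stable manifolds.

We give a direct argument that needs none of these tools and no gap.

\begin{thm}\label{thm criterion}
Every coexpanding IFS in $\Diff^1(M,\mu)$ is $C^1$-stably ergodic.
\end{thm}

Uniform systems are coexpanding (Lemma \ref{lem uniform}), so this contains the
criterion of \cite[Proposition 2]{Z}.

\begin{cor}\label{cor Z}
A uniform IFS in $\Diff^1(M,\mu)$ is ergodic. In particular it is transitive,
and each of its closed invariant sets is null or equal to $M$.
\end{cor}

The next two theorems contain the two applications, \cite[Theorems 3 and 4]{Z}.
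The first was obtained in this form in \cite{DDZ}.

\begin{thm}\label{thm sphere}
For each $d\ge2$ there is $r_0$ with the following property. If $R_1,\dots,R_m$
generate a dense subgroup of $\SO(d+1)$, then there is $\epsilon>0$ such that
every IFS $\{f_i\}_{i=1}^m\subset\Diff^\infty(\Sph^d,\mu)$ with
$\max_i d_{C^{r_0}}(f_i,R_i)<\epsilon$ is ergodic.
\end{thm}

\begin{thm}\label{thm group}
Let $2\le r\le\infty$, and let $g\in\Diff^r(M,\mu)$ have a uniformly dominated
splitting (Definition \ref{def dom}). For every sufficiently large $L$, the
tuples $(f_1,\dots,f_L)$ for which $\{g,f_1,\dots,f_L\}$ is $C^1$-stably ergodic
form a $C^1$ open and $C^r$ dense subset of $\Diff^r(M,\mu)^L$.
\end{thm}

In both cases transitivity, and the statement about closed invariant sets,
follow from Lemma \ref{lem trans}. Theorem \ref{thm group} drops the hypothesis
of \cite{Z} that one of the two bundles be $\theta$-H\"older with
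$\theta>d/(d+1)$. Like the proofs in \cite{Z,DDZ}, our proof of Theorem
\ref{thm sphere} starts from the KAM alternative of \cite{DK}, which we quote
and do not reprove. What we replace is the passage from growth of derivatives to
triviality of invariant sets. Theorem \ref{thm criterion} uses only textbook
analysis.

Here is the idea. Measure the smoothness of a function $u$ by
\[
K(t)=\inf_v\ \norm{u-v}_{L^2}^2+t\norm{dv}_{L^2}^2 .
\]
If $u$ is invariant, then $v\circ f_i$ is exactly as close to $u$ as $v$ is.
Hence $K(t)$ does not change when the norm $|\xi|$ on covectors is replaced by
$|f_{i*}\xi|$. In a flat chart, $K(t)$ is the integral of
$t|\xi|^2/(1+t|\xi|^2)$ against $|\hat u|^2$. Integration with respect to $dt/t$
turns this weight into $\log(1+s|\xi|^2)$. That is a convex function of
$\log|\xi|$, so coexpansion makes it increase on average. Comparing the increase
with the error made in passing to charts gives $u\in H^1$, and an indicator
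function in $H^1$ is constant.

The idea of reading coexpansion as a drift of frequencies, which forces
regularity of invariant functions, comes from \cite{DD}. The quantity $K(t)$ is
the quadratic version of Peetre's $K$-functional \cite{BL}. Our use of a
quadratic partition of unity is the IMS localisation, and the argument as a
whole resembles the virial argument of Mourre theory; see \cite{CFKS} for both.
The deduction of Theorem \ref{thm group} follows the scheme of \cite{Z}, with
covectors in place of subspaces and a volume bound in place of a dimension
count.

\subsection{Plan of the paper}
Section \ref{sec prelim} collects the background. Section \ref{sec main}
contains the main argument, which proves the regularity of invariant functions.
Section \ref{sec trans} produces coexpanding systems from a dominated splitting,
and is needed only for Theorem \ref{thm group}. The theorems are deduced in
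Section \ref{sec proofs}.

\section{Preliminary}\label{sec prelim}

\subsection{Invariant sets and Sobolev functions}

\begin{lemma}\label{lem trans}
An ergodic IFS is transitive, and any closed set $\Gamma$ with
$f_i(\Gamma)\subset\Gamma$ for all $i$ is null or equal to $M$.
\end{lemma}

\begin{proof}
Since $\mu$ is finite and preserved, a set mapped into itself by every $f_i$, or
by every $f_i^{-1}$, is invariant modulo null sets. So $\Gamma$ is null or
conull, and a closed conull set is $M$. Likewise
$\bigcup_{|\omega|\ge1}f_\omega^{-1}(U)$ is conull for each nonempty open $U$.
Letting $U$ run through a countable base, we see that almost every orbit is
dense.
\end{proof}

Functions on $M$ are real valued, $\norm{\cdot}$ is the $L^2$ norm, and $H^1$ is
the space of $L^2$ functions whose differential is in $L^2$. If
$f\in\Diff^1(M,\mu)$ and $v\in H^1(M)$, then $v\circ f\in H^1(M)$, and the chain
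rule reads $f_*\big(d(v\circ f)_x\big)=dv_{f(x)}$. Thus
\begin{equation}\label{chain}
\norm{v\circ f}=\norm v,\qquad \norm{f_*\,d(v\circ f)}=\norm{dv}.
\end{equation}

Every point of $M$ lies in a smooth chart that carries $\mu$ to Lebesgue
measure. Indeed, if $\mu=\varrho(x)\,dx$ near the origin of some chart, it
suffices to replace $x_1$ by $\int_0^{x_1}\varrho(y,x_2,\dots,x_d)\,dy$. We call
these \emph{volume charts}.

\subsection{Dominated splittings}

\begin{defi}\label{def dom}
A \emph{uniformly dominated splitting} for $g$ is a continuous $Dg$-invariant
splitting $TM=E_1\oplus E_2$ into nonzero bundles such that, for some constants
$a_1<a_2$, we have $|Dg(v)|<e^{a_1}$ for unit vectors $v\in E_1$ and
$|Dg(v)|>e^{a_2}$ for unit vectors $v\in E_2$.
\end{defi}

We use the classical fact that, if $g$ is $C^2$, then $E_1$ and $E_2$ are
H\"older continuous with some positive exponent \cite[(3.8)]{HPS}.

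\subsection{Perturbations of rotations}

The following alternative is due to Dolgopyat and Krikorian
\cite[Theorem 1, Lemma 4 and Corollary 4(a)]{DK}. A step in their KAM scheme was
corrected in \cite{DeW}. The formulation below is recorded in
\cite[Proposition 2.1 and its proof]{DDZ}.

\begin{thm}[\cite{DK}]\label{thm DK}
For each $d\ge2$ there is $r_0$ with the following property. Let $R_1,\dots,R_m$
generate a dense subgroup of $\SO(d+1)$, and let $\delta>0$. Then there is
$\epsilon>0$ such that every IFS $\{f_i\}\subset\Diff^\infty(\Sph^d,\mu)$ with
$\max_id_{C^{r_0}}(f_i,R_i)<\epsilon$ satisfies one of the following.
\begin{enumerate}
\item[(a)] For some $h\in\Diff^\infty(\Sph^d)$, each $hf_ih^{-1}$ is a rotation
within distance $\delta$ of $R_i$.
\item[(b)] For some $n\ge1$, we have
$\sum_{|\omega|=n}\log|\det(D_xf_\omega|_E)|>0$ for every $x$ and every
hyperplane $E\subset T_x\Sph^d$.
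\end{enumerate}
\end{thm}

We also recall that the $m$-tuples generating a dense subgroup of $\SO(d+1)$
form an open set when $d\ge2$. Indeed, a compact connected semisimple Lie group
has an $\epsilon_0>0$ such that every $\epsilon_0$-dense subset generates a
dense subgroup (see \cite[Section 2]{DeW}). One applies this to finitely many
words in the generators.

\section{From averaged growth of covectors to ergodicity}\label{sec main}

\subsection{Averaged growth}

Write $P_V$ for the orthogonal projection onto $V$. In \cite[Definition 8]{Z},
an IFS is called \emph{uniform} if there are integers $n\ge1$ and
$1\le b\le d-1$, and real numbers $\kappa_1>0$ and $\kappa_2<\kappa_1$, such
that every subspace $E\subset T_xM$ of codimension $b$ satisfies
\begin{align}
m^{-n}\sum_{|\omega|=n}\log\
\max_{v\in E^\perp,\,|v|=1}|P_{(D_xf_\omega E)^\perp}D_xf_\omega v|
&<-n\kappa_1, \label{unif1}\\
m^{-n}\sum_{|\omega|=n}\log\ \min_{v\in E,\,|v|=1}|D_xf_\omega v|
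&>-n\kappa_2. \notag
\end{align}
We need only the first inequality.

\begin{lemma}\label{lem uniform}
Each of \eqref{unif1} and alternative \textup{(b)} of Theorem \ref{thm DK}
implies \eqref{coexp}.
\end{lemma}

\begin{proof}
Let $\xi=\langle v,\cdot\rangle$ be a unit covector at $x$. Choose
$E\subset\ker\xi$ of codimension $b$, so that $v\in E^\perp$. Put
$A=D_xf_\omega$ and $\zeta=(f_\omega)_*\xi$. Since $\zeta$ vanishes on $AE$,
\[
1=\zeta(Av)=\zeta(P_{(AE)^\perp}Av)\le|\zeta|\,|P_{(AE)^\perp}Av| .
\]
Taking logarithms and summing over $\omega$ proves the first claim. If $b=1$,
the inequality is an equality. In that case we also have
$1=|\det A|=|\det(A|_E)|\,|P_{(AE)^\perp}Av|$. So $|\zeta|=|\det(A|_E)|$, which
proves the second claim.
\end{proof}

The rest of this section proves the following.

\begin{prop}\label{prop main}
Let $\{f_i\}_{i=1}^m\subset\Diff^1(M,\mu)$ be coexpanding. If $u\in L^2(M)$ and
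$u\circ f_i=u$ almost everywhere for all $i$, then $u\in H^1(M)$.
\end{prop}

Replacing the IFS by $\{f_\omega\}_{|\omega|=n}$, we may assume that $n=1$ in
\eqref{coexp}. By compactness there is then $\lambda>1$ such that
\begin{equation}\label{lambda}
\prod_{i=1}^m|f_{i*}\xi|^{2/m}\ge\lambda^6|\xi|^2
\qquad\text{for all }\xi\in T^*M .
\end{equation}
Set $f_0=\mathrm{id}$. Below, $C$ denotes constants that depend only on the IFS
and on the choices made in the next paragraph.

\subsection{The action in charts}

Cover $M$ by volume charts $O_1,\dots,O_J$, with marked points $x_j\in O_j$. We
identify $O_j$ with a subset of $\R^d$, and covectors over $O_j$ with pairs
$(x,\xi)\in O_j\times\R^d$. For $0\le i\le m$, define a positive definite
quadratic form on $\R^d$ by
\[
q_{ij}(\xi)=|f_{i*}(x_j,\xi)|^2 .
\]
Since the $Df_i$ are continuous, the charts can be chosen so small that
\begin{equation}\label{freeze}
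\lambda^{-2}q_{ij}(\xi)\le|f_{i*}(x,\xi)|^2\le\lambda^2q_{ij}(\xi)
\qquad(x\in O_j,\ \xi\in\R^d,\ 0\le i\le m).
\end{equation}
Fix smooth functions $\chi_j$, compactly supported in $O_j$, with
$\sum_j\chi_j^2=1$.

Let $X$ be the disjoint union of $J$ copies of $\R^d$, with Lebesgue measure. A
function on $X$ is a tuple $w=(w_j)$. We write $\hat w=(\hat w_j)$ for its
unitary Fourier transform, and $q_i$ for the function $(q_{ij})_j$ on $X$. For
$w\in H^1(X)$, set
\[
D_i(w)^2=\sum_j\int_{\R^d}q_{ij}(dw_j)\,dx=\int_Xq_i\,|\hat w|^2\,d\xi .
\]
The second equality is Plancherel's theorem.

\begin{lemma}\label{lem charts}
Define $\cS:L^2(M)\to L^2(X)$, $\cG:L^2(X)\to L^2(M)$ and
$T_i:L^2(X)\to L^2(X)$ by
\[
\cS v=(\chi_jv)_j,\qquad \cG w=\sum_j\chi_jw_j,\qquad
T_iw=\cS\big((\cG w)\circ f_i\big).
\]
Then $\cS$ is an isometry, $\cG\cS=\mathrm{id}$ and $\norm{T_i}\le1$. The three
operators map $H^1$ to $H^1$, and
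\begin{equation}\label{energy}
D_i(T_iw)^2\le\lambda^5D_0(w)^2+C\norm w^2
\qquad(w\in H^1(X),\ 1\le i\le m).
\end{equation}
\end{lemma}

\begin{proof}
The charts preserve volume and $\sum\chi_j^2=1$, so $\cS$ is an isometry and
$\cG\cS=\mathrm{id}$. By the Cauchy--Schwarz inequality $\norm\cG\le1$. Hence
$\norm{T_i}\le1$ by \eqref{chain}.

For $v\in H^1(M)$ we have $d(\chi_jv)=\chi_j\,dv+v\,d\chi_j$. The triangle
inequality and \eqref{freeze} give
\begin{equation}\label{cut}
D_i(\cS v)\le\Big(\sum_j\int_{O_j}\chi_j^2\,q_{ij}(dv)\,d\mu\Big)^{1/2}+C\norm v
\le\lambda\norm{f_{i*}dv}+C\norm v .
\end{equation}
For $w\in H^1(X)$ we have $d(\cG w)=\sum\chi_j\,dw_j+\sum w_j\,d\chi_j$. At each
$x\in M$, the Cauchy--Schwarz inequality and \eqref{freeze} with $i=0$ give
$|\sum\chi_j\,dw_j|^2\le\lambda^2\sum_{j:\,x\in O_j}q_{0j}(dw_j)$. Therefore
\begin{equation}\label{glue}
\norm{d(\cG w)}\le\lambda D_0(w)+C\norm w .
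\end{equation}
Apply \eqref{cut} to $v=(\cG w)\circ f_i$, and then use \eqref{chain} and
\eqref{glue}. We get $D_i(T_iw)\le\lambda^2D_0(w)+C\norm w$. Since
$\lambda^5>\lambda^4$, squaring yields \eqref{energy}.
\end{proof}

\subsection{Regularity of invariant functions}

\begin{proof}[Proof of Proposition \ref{prop main}]
Let $\phi=\cS u$, and let $\sigma=|\hat\phi|^2d\xi$. This is a finite measure on
$X$. The invariance of $u$ gives $T_i\phi=\phi$.

For $c\ge0$ and $a\in\mathbb C$, the minimum of $|a-z|^2+c|z|^2$ over
$z\in\mathbb C$ is $\frac c{1+c}|a|^2$, and it is attained at $z=a/(1+c)$. By
Plancherel's theorem it follows that, for $t>0$ and $0\le i\le m$,
\begin{equation}\label{K}
\min_{w\in H^1(X)}\ \norm{\phi-w}^2+tD_i(w)^2=\int\frac{tq_i}{1+tq_i}\,d\sigma .
\end{equation}
The minimiser is given by $\hat w=\hat\phi/(1+tq_i)$, so it satisfies
$\norm w\le\norm\phi=\norm u$.

Let $w$ be the minimiser for the index $0$ and the parameter $\lambda^5t$. We
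use $T_iw$ as a competitor for the index $i$ and the parameter $t$. Since
$\phi-T_iw=T_i(\phi-w)$, Lemma \ref{lem charts} gives
\begin{align*}
\int\frac{tq_i}{1+tq_i}\,d\sigma
&\le\norm{\phi-T_iw}^2+tD_i(T_iw)^2\\
&\le\norm{\phi-w}^2+\lambda^5tD_0(w)^2+Ct\norm u^2\\
&=\int\frac{\lambda^5tq_0}{1+\lambda^5tq_0}\,d\sigma+Ct\norm u^2 .
\end{align*}
Subtract the last integral from both sides, divide by $t$, and integrate over
$0<t<s$. The result is
\begin{equation}\label{log}
\int\log\frac{1+sq_i}{1+\lambda^5sq_0}\,d\sigma\le Cs\norm u^2
\qquad(s>0,\ 1\le i\le m).
\end{equation}
Fubini's theorem applies here because
$\int_0^\infty\big|\frac a{1+ta}-\frac b{1+tb}\big|\,dt=|\log(a/b)|$ for
$a,b>0$, the function $\log(q_i/q_0)$ is bounded away from the null set
$\{\xi=0\}$, and $\sigma$ is finite.

The function $y\mapsto\log(1+e^y)$ is convex and increasing. By Jensen's
inequality and \eqref{lambda} at the points $x_j$,
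\[
\frac1m\sum_{i=1}^m\log(1+sq_i)
\ge\log\Big(1+s\prod_{i=1}^mq_i^{1/m}\Big)\ge\log(1+\lambda^6sq_0).
\]
Averaging \eqref{log} over $i$ therefore gives
\[
\int\frac1s\log\frac{1+\lambda^6sq_0}{1+\lambda^5sq_0}\,d\sigma\le C\norm u^2 .
\]
The integrand is nonnegative, and it tends to $(\lambda^6-\lambda^5)q_0$ as
$s\to0$. By Fatou's lemma, $\int q_0|\hat\phi|^2d\xi<\infty$. Thus
$\phi\in H^1(X)$, and $u=\cG\phi\in H^1(M)$.
\end{proof}

\section{General position and growth of covectors}\label{sec trans}

Let $N$ be the unit cotangent bundle of $M$, with its natural volume $\Vol$. It
has dimension $2d-1$. A diffeomorphism $f$ acts on $N$ by
$\tilde f(\xi)=f_*\xi/|f_*\xi|$. Let $F\subset TM$ be a nonzero
$\theta$-H\"older subbundle, where $0<\theta\le1$. For a covector $\xi$, let
$\rho(\xi)$ be the norm of its restriction to $F$. Fix an integer
$k>(2d-1)/\theta$.

\begin{defi}
A tuple $(f_1,\dots,f_L)$ is \emph{in general position} if, for every
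$\xi\in N$, fewer than $k$ indices $i$ satisfy $\rho(f_{i*}\xi)=0$.
\end{defi}

\begin{lemma}\label{lem generic}
For $2\le r\le\infty$ and $L\ge k$, tuples in general position are $C^r$ dense
in $\Diff^r(M,\mu)^L$.
\end{lemma}

\begin{proof}
There are smooth divergence free vector fields $V_1,\dots,V_\ell$ whose lifts to
$N$ span every tangent space of $N$. To see this, take a volume chart around a
given point of $M$. The lifts of the infinitesimal translations and rotations of
the chart span the tangent spaces of $N$ over that point. Each such field $V$
can be extended from a neighbourhood of the point to a divergence free field on
$M$: write $\iota_V\,dx=d\beta$ and multiply $\beta$ by a cutoff. By
compactness, finitely many of these fields suffice.

For $b\in\R^\ell$, let $\Phi_b$ be the time one map of $\sum b_jV_j$. There is a
closed ball $B$ centred at $0$ on which $b\mapsto\tilde\Phi_b(\xi)$ is a
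submersion for every $\xi\in N$. By the local form of submersions and the
compactness of $B\times N$,
\[
\Leb\{b\in B:\tilde\Phi_b(\xi)\in Z\}\le C\Vol(Z)
\qquad(\xi\in N,\ Z\subset N\text{ Borel}).
\]
In each fibre of $N$, the set $\{\rho\le\eta\}$ lies in a slab
$\{|\xi(e)|\le\eta\}$, where $e\in F$ is a unit vector. So
$\Vol\{\rho\le\eta\}\le C\eta$, and
\begin{equation}\label{slab}
\Leb\{b\in B:\rho(\tilde\Phi_b(\xi))\le\eta\}\le C\eta
\qquad(\xi\in N,\ \eta>0).
\end{equation}

Now fix $f_1,\dots,f_L\in\Diff^r(M,\mu)$; constants may depend on this tuple.
For $(b^1,\dots,b^L)\in B^L$, put $f_i'=\Phi_{b^i}\circ f_i$. Since $r\ge2$, the
functions $\rho\circ\tilde f_i'$ are $\theta$-H\"older on $N$, uniformly in the
parameters. Take a $\delta$-net of $N$ with at most $C\delta^{-(2d-1)}$ points.
If $(f_i')$ is not in general position, then some point $\xi$ of the net
satisfies
\[
\rho\big(\tilde\Phi_{b^i}(\tilde f_i(\xi))\big)\le C\delta^\theta
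\]
for $k$ distinct indices $i$. These conditions involve different variables
$b^i$. By \eqref{slab}, the parameters for which this happens have measure at
most $C\delta^{k\theta-(2d-1)}$, which tends to $0$ with $\delta$. So $(f_i')$
is in general position for almost every parameter. Finally, $f_i'\to f_i$ in
$C^r$ as $b^i\to0$.
\end{proof}

\begin{prop}\label{prop growth}
Let $g\in\Diff^1(M,\mu)$ preserve $F$, and suppose that
$\norm{Dg|_F}\le e^{-\alpha}$ and $\norm{Dg}\le e^\Lambda$ everywhere, with
$\alpha,\Lambda>0$. Let $L>k(1+\Lambda/\alpha)$, and let $(f_1,\dots,f_L)$ be in
general position. Then $\{g^K\circ f_i\}_{i=1}^L$ is coexpanding for all large
$K$.
\end{prop}

\begin{proof}
The $k$-th smallest of the numbers $\rho(f_{i*}\xi)$ is a positive continuous
function of $\xi\in N$. Hence there is $\tau>0$ such that, for every $\xi\in N$,
we have $|f_{i*}\xi|\ge\tau$ for all $i$, and $\rho(f_{i*}\xi)\ge\tau$ for at
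least $L-k$ indices $i$. For any covector $\zeta$, the identity
$\zeta(v)=(g^K_*\zeta)(Dg^Kv)$ gives
\[
|g_*^K\zeta|\ge e^{K\alpha}\rho(\zeta),\qquad
|g^K_*\zeta|\ge e^{-K\Lambda}|\zeta| .
\]
We use the first bound for $L-k$ of the good indices, and the second bound for
the remaining $k$ indices:
\[
\sum_{i=1}^L\log|(g^K\circ f_i)_*\xi|
\ge L\log\tau+K\big((L-k)\alpha-k\Lambda\big).
\]
The right hand side is positive for large $K$.
\end{proof}

\section{Proof of the main theorems}\label{sec proofs}

\begin{proof}[Proof of Theorem \ref{thm criterion}]
Let $u$ be the indicator function of a set that is invariant modulo null sets.
By Proposition \ref{prop main}, $u\in H^1(M)$. Since $u$ is bounded and $u=u^2$,
the product rule gives $(1-2u)\,du=0$. As $1-2u=\pm1$, we have $du=0$. Thus $u$
is constant, because $M$ is connected, and the IFS is ergodic. Stability follows
because \eqref{coexp} is a $C^1$ open condition, by the compactness of the unit
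cotangent bundle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor Z}]
Combine Lemma \ref{lem uniform}, Theorem \ref{thm criterion} and Lemma
\ref{lem trans}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sphere}]
Choose $\delta$ so that any rotations $\delta$-close to $R_1,\dots,R_m$ generate
a dense subgroup, and apply Theorem \ref{thm DK}. In case (b) the IFS is
coexpanding by Lemma \ref{lem uniform}, and hence ergodic by Theorem
\ref{thm criterion}. In case (a), let $A$ be invariant modulo null sets. The
indicator function of $h(A)$ is fixed by a dense subgroup of $\SO(d+1)$. The
action on $L^2$ is continuous, so it is fixed by all of $\SO(d+1)$, and is
therefore constant. Hence $A$ is null or conull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm group}]
The set in question is $C^1$ open by definition, so we only need to prove
density. In Definition \ref{def dom}, either $a_1<0$ or $a_2>0$. Thus $g$
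uniformly contracts $E_1$, or $g^{-1}$ uniformly contracts $E_2$. Replacing $g$
by $g^{-1}$ does not affect $C^1$-stable ergodicity. So we may assume that $g$
uniformly contracts one of the two bundles, which we call $F$. It is
$\theta$-H\"older for some $\theta\in(0,1]$.

Take $k,\alpha,\Lambda$ as in Section \ref{sec trans}; they depend only on $g$.
Let $L>k(1+\Lambda/\alpha)$. By Lemma \ref{lem generic} and Proposition
\ref{prop growth}, for a $C^r$ dense set of tuples $(f_1,\dots,f_L)$ there is
$K$ such that $\{g^K\circ f_i\}_{i=1}^L$ is coexpanding. By Theorem
\ref{thm criterion} this IFS is $C^1$-stably ergodic. The maps $g^K\circ f_i$
depend continuously on $(g,f_i)$ in the $C^1$ topology, and they preserve every
set that $g$ and the $f_i$ preserve. Hence $\{g,f_1,\dots,f_L\}$ is
$C^1$-stably ergodic as well.
\end{proof}

\end{document}
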